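\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumitem,fullpage}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Cat}{\mathcal{C}}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\artanh}{artanh}
\DeclareMathOperator{\ddiv}{div}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Area Bounds for Minimal Surfaces in a Slab}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the marginally stable catenoid has least area among all minimal surfaces properly immersed in a slab of $\R^3$. This was conjectured by Bernstein-Breiner, who treated embedded annuli, and was known by work of Choe-Daniel under an orientation hypothesis on the horizontal sections.
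\end{abstract}
\maketitle

\section{Introduction}
\label{S:intro}

A minimal surface in a euclidean ball obeys a sharp lower area bound if it has free boundary \cite{FS, Brendle} or passes through a prescribed point \cite{BH}, and the extremal surfaces are flat disks. In a slab no such condition is needed, but the expected extremal surface is curved. Building on work of Osserman-Schiffer \cite{OS}, Bernstein-Breiner \cite{BB} showed that the least area of an embedded minimal annulus spanning a slab is attained by a symmetric, marginally stable piece of a catenoid. They conjectured that the hypothesis on the topology can be dropped. Choe-Daniel \cite{CD} confirmed this for orientable surfaces whose horizontal sections consist of curves with the same orientation. Here we prove the conjecture in general.

Let $(x,y,z)$ be the coordinates on $\R^3$, let $T\approx 1.1997$ be the positive solution of $T\tanh T=1$, and set
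\[
U:=\{|z|<T\},\qquad \Cat:=\{x^2+y^2=\cosh^2z\}\cap U.
\]

\begin{theorem}
\label{Tmain}
Let $\Sigma$ be a nonempty minimal surface without boundary, properly immersed in the open slab $U$. Then $|\Sigma|\geq|\Cat|=2\pi T\cosh^2T$. Equality holds exactly when $\Sigma$ is a horizontal translate of $\Cat$.
\end{theorem}

The surface may have any topology and need not be embedded or orientable. By scaling, the least area in a slab of height $d$ is $\frac{\pi\cosh^2T}{2T}d^2\approx4.29\,d^2$. We say that a compact connected immersed surface \emph{spans} a slab if its boundary lies in the two boundary planes and meets both. The interior of a spanning minimal surface is properly immersed in the open slab, so Theorem \ref{Tmain} applies to it. The proof also gives the corresponding bound for length.

\begin{theorem}
\label{Tlength}
If a minimal surface $M$ spans a slab of height $d$, then $|\partial M|\geq2\pi d\sinh T\approx9.48\,d$. The closure of $\Cat$ attains equality.
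\end{theorem}

Sharp length conditions of this kind were known for annuli \cite{OS} and for surfaces with a single simple closed boundary curve in each plane \cite{BB}. Theorem \ref{Tlength} allows any number of boundary curves.

The last step of the proof resembles an argument of Freidin-McGrath \cite{FM}, who adapted the calibration of \cite{Brendle} to balls in the sphere. They integrate a one-parameter family of vector fields against a weight $h$, and determine $h$ from differential equations which make an unwanted boundary term cancel. They then check that $h\geq0$, so that the inequalities satisfied by the individual fields can be added. Our counterpart of their field is
\begin{equation}
\label{EW}
W=m(z)\nabla z-\int_0^Th(s)\,\Phi_s\,ds,\qquad \Phi_s:=-\mathbf 1_{\{|z|<s\}}\artanh(\nu_3)\,\nabla z,
\end{equation}
where $\nu_3$ is the vertical component of the unit normal. The function $\artanh\nu_3$ is the logarithm of the modulus of the Gauss map, which is also the quantity used in \cite{CD}. On a minimal surface, the divergence of $\Phi_s$ in $\{|z|<s\}$ integrates to the total curvature of the horizontal sections. The Gauss-Bonnet theorem therefore provides a source at every height, and this takes the place of the pole in \cite{Brendle, FM}.

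The difficulty is that a hole in a section contributes $-2\pi$ to this source, so $W$ cannot be applied directly to a general $\Sigma$. We keep the superposition in \eqref{EW}, but estimate the term belonging to each $s$ on an auxiliary closed surface whose sections have no holes.

That surface bounds a mean-convex hull in the sense of Spadaro \cite{Spadaro}. The idea of using this hull to fill holes in planar sections is due to Topping \cite{Topping}, who combined it with a Crofton formula to prove his diameter conjecture for embedded surfaces. Miura \cite{Miura2} extended that result to immersed surfaces, possibly with boundary. The conversion of boundary length into the mean curvature of a thin closed surface appears already in \cite{Miura1}. To obtain estimates which are sharp on catenoids we add two ingredients. We use a single family of parallel planes, which introduces the weight $1-\nu_3\artanh\nu_3$ (see \ref{Lsections}). We also reflect the surface repeatedly before taking its hull, which retains the angle at which it meets the planes (see \ref{Lupper}).

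\section{Notation and auxiliary results}
\label{S:notation}

Immersions are smooth up to the boundary, and area and length are counted with multiplicity. Let $e=(0,0,1)$. On a surface with a local unit normal $\nu$, we write $\nabla$ for the tangential gradient, $A=d\nu$ for the shape operator, $H=\operatorname{tr}A$, and $\nu_3=\langle\nu,e\rangle$. On the boundary of a domain $\nu$ points outward, so the unit sphere has $H=2$. On a $C^{1,1}$ surface, $A$ is bounded and defined almost everywhere.

Where $\nabla z\neq0$, let $\tau$ be a horizontal unit tangent vector and set $\kappa=\langle A\tau,\tau\rangle$. Elsewhere set $\kappa=0$. Then
\begin{equation}
\label{Ebasic}
|\nabla z|^2=1-\nu_3^2,\qquad \Delta z=-H\nu_3,\qquad
\langle\nabla\nu_3,\nabla z\rangle=\langle A\nabla z,\nabla z\rangle=(1-\nu_3^2)(H-\kappa).
\end{equation}
The level curves of $z$ have planar curvature $\kappa/|\nabla z|$, when cooriented by the horizontal part of $\nu$.

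\begin{definition}
\label{Dpsi}
Where $\nabla z\neq0$, define $\alpha\geq0$ by $|\nabla z|=\sech\alpha$. Define $\omega$ on $[-1,1]$ and $\psi$ on $[0,\infty)$ by
\[
\omega(u)=\max\{1-u\artanh u,\,0\},\quad \omega(\pm1)=0,\qquad
\psi(\alpha)=\int_0^\alpha\omega(\tanh t)\sech t\,dt.
\]
\end{definition}

\begin{remark}
\label{Rpsi}
Since $(t\sech t)'=(1-t\tanh t)\sech t$, we have $\psi(\alpha)=\alpha\sech\alpha$ for $\alpha\leq T$. For $\alpha\geq T$, $\psi$ equals its maximum value $T\sech T=1/\sinh T$. On $\Cat$ we have $\alpha=|z|$, and
\[
|\Cat|=4\pi\int_0^T\cosh^2s\,ds=2\pi T\cosh^2T.
\]
\end{remark}

\begin{lemma}
\label{Lproper}
Let $\Sigma$ be as in Theorem \ref{Tmain}, with finite area, and denote $\Sigma_s=\Sigma\cap\{|z|\leq s\}$.
\begin{enumerate}[label=\emph{(\roman*).}]
\item $\Sigma_s$ is compact for $s<T$. The function $z$ has isolated critical points and maps each component of $\Sigma$ onto $(-T,T)$.
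\item The flux $F:=\int_{\Sigma\cap\{z=t\}}|\nabla z|$ is the same for all regular values $t$.
\item If $s\in(0,T)$ and $\pm s$ are regular values, each component of $\Sigma_s$ spans $\{|z|\leq s\}$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $\Sigma_s$ were not compact, its image would be unbounded by properness. There would then be infinitely many disjoint balls of radius $\rho=(T-s)/2$ centered on it. By the monotonicity formula each contains area at least $\pi\rho^2$, a contradiction. Thus $z:\Sigma\to(-T,T)$ is proper.

As $\R^3$ contains no closed minimal surface, the harmonic function $z$ is nonconstant on each component. It therefore has isolated critical points and is an open map. Being proper it is also closed, and (i) follows. The divergence theorem gives (ii), and the maximum principle gives (iii).
\end{proof}

The next proposition separates the proof of Theorem \ref{Tmain} into an inequality for each $\Sigma_s$ and a choice of weights.

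\begin{prop}
\label{Preduce}
Let $\Sigma$ be as in Lemma \ref{Lproper}, and suppose that
\begin{equation}
\label{Eslab}
\int_{\partial\Sigma_s}\psi(\alpha)\geq4\pi s\qquad\text{for almost every }s\in(0,T).
\end{equation}
Suppose also that there are functions $h\in C^0([0,T])$ and $m\in C^1([0,T])$ such that:
\begin{enumerate}[label=\emph{(\roman*).}]
\item $h\geq0$.
\item $m(0)=m(T)=0$.
\item $m'(s)+h(s)\psi(\alpha)\cosh\alpha\leq\cosh^2\alpha$ for all $s\in[0,T]$ and $\alpha\geq0$, with equality exactly when $\alpha=s$.
\end{enumerate}
Then $|\Sigma|\geq|\Cat|$, with equality only if $\Sigma$ is a horizontal translate of $\Cat$.
\end{prop}
\begin{proof}
Divide (iii) by $\cosh\alpha$. The coarea formula, \ref{Lproper}.(ii), \eqref{Eslab} and (i) give
\begin{equation}
\label{Echain}
\begin{aligned}
|\Sigma|=\int_0^T\int_{\partial\Sigma_s}\cosh\alpha\ ds
&\geq\int_0^T\Big(m'(s)\int_{\partial\Sigma_s}|\nabla z|+h(s)\int_{\partial\Sigma_s}\psi(\alpha)\Big)ds\\
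&\geq\int_0^T\big(2Fm'(s)+4\pi s\,h(s)\big)\,ds.
\end{aligned}
\end{equation}
Taking $\alpha=s$ in (iii) shows that $s\,h(s)=\cosh^2s-m'(s)$. By (ii) the terms containing $m'$ integrate to zero, so the last integral equals $|\Cat|$.

If $|\Sigma|=|\Cat|$, then (iii) forces $\alpha=|z|$ almost everywhere, and hence $|\nabla z|=\sech z$ on $\Sigma$. In any component, take a small disk on which $z>0$ and choose its normal so that $\nu_3=-\tanh z$. By \eqref{Ebasic}, $\kappa=\sech^2z$. The level curves are therefore arcs of circles of radius $\cosh z$, and the horizontal part of $\nu$ points away from their centers.

Some horizontal translate of $\Cat$ contains one of these arcs and has the same normal along it. By uniqueness for Bj\"orling's problem and analytic continuation, the whole component is immersed in that translate. The immersion is proper, so it is a covering. Since $|\Sigma|=|\Cat|$, there is one component and the covering has one sheet.
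\end{proof}

The constant in \eqref{Eslab} comes from the following lemma.

\begin{lemma}
\label{Lsections}
Let $E\subset\R^3$ be a compact domain with $C^{1,1}$ boundary and $H\geq0$ almost everywhere. Suppose $E$ contains every smooth Jordan domain in a horizontal plane whose boundary lies in $E$. Then
\[
\int_{\partial E}\omega(\nu_3)H\geq2\pi\,|z(E)|,
\]
where $|z(E)|$ is the measure of the set of heights attained on $E$.
\end{lemma}
\begin{proof}
Fix $\lambda\in(0,1)$ and let $f(u)=\artanh(\lambda u)$. The tangent field $-f(\nu_3)\nabla z$ is Lipschitz on the closed surface $\partial E$, and by \eqref{Ebasic}
\[
\ddiv\big(-f(\nu_3)\nabla z\big)=q_\lambda\,(\kappa-H)+\nu_3f(\nu_3)H,\qquad
q_\lambda:=\frac{\lambda(1-\nu_3^2)}{1-\lambda^2\nu_3^2}\in[0,1].
\]
Integrating and using $H\geq0$,
\[
\int_{\partial E}q_\lambda\,\kappa=\int_{\partial E}\big(q_\lambda-\nu_3f(\nu_3)\big)H
\leq\int_{\partial E}\max\{1-\nu_3f(\nu_3),\,0\}\,H.
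\]
As $\lambda\nearrow1$, $q_\lambda\to1$ wherever $\nabla z\neq0$. Dominated convergence and the coarea formula give
\begin{equation}
\label{Ecoarea}
\int_{\partial E}\omega(\nu_3)H\geq\int_{\partial E}\kappa
=\int_\R\Big(\int_{\partial E\cap\{z=t,\ \nabla z\neq0\}}\frac{\kappa}{|\nabla z|}\Big)dt.
\end{equation}

Sard's theorem holds for $C^{1,1}$ functions of two variables \cite{Bates}. So for almost every $t\in z(E)$, the section $E_t=E\cap\{z=t\}$ is a nonempty compact planar domain with $C^{1,1}$ boundary, and the inner integral in \eqref{Ecoarea} is the total signed curvature of $\partial E_t$. Each component of $E_t$ is a disk. Otherwise some smooth Jordan curve in $E_t$ would enclose a point outside $E$, contrary to hypothesis. The inner integral is thus at least $2\pi$.
\end{proof}

Call a set $\Theta\subset\R^3$ a \emph{global barrier} if it contains every compact minimal surface whose boundary lies in $\Theta$. The \emph{mean-convex hull} $\Omega^{mc}$ of a set $\Omega$ is the intersection of all global barriers containing $\Omega$. It is itself a global barrier, and it lies in the convex hull of $\Omega$. We shall apply the barrier property only to planar Jordan domains.

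\begin{theorem}[Spadaro \cite{Spadaro}]
\label{TSpadaro}
If $\Omega\subset\R^3$ is a compact domain with $C^{1,1}$ boundary, then so is $\Omega^{mc}$, and $\partial\Omega^{mc}\setminus\Omega$ is a minimal surface.
\end{theorem}

\section{Constructing $E$}
\label{S:E}

Throughout this section $M$ is a minimal surface spanning $\{0\leq z\leq d\}$. By the maximum principle and the Hopf lemma, $0<z<d$ in the interior of $M$ and $\nabla z\neq0$ along $\partial M$.

\subsection*{The hull of a reflected chain}
A neighborhood of an immersed surface generally has corners, so Theorem \ref{TSpadaro} does not apply to it. We remove the corners with the following fact about the obstacle problem for perimeter (cf.\ \cite{BM, BK}), whose proof is included in the appendix.

\begin{lemma}
\label{Lobstacle}
Let $K\subset\R^3$ be compact and nonempty, let $r>0$, and let $K_r=\{\dist(\cdot,K)<r\}$. There is a compact domain $\Omega\supset K_r$ with $C^{1,1}$ boundary such that $H\geq0$ almost everywhere on $\partial\Omega$, and $H=0$ on $\partial\Omega\cap\{\dist(\cdot,K)>r\}$.
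\end{lemma}

\begin{definition}
\label{DE}
Let $M_0=M$, and for $i\geq1$ let $M_i$ be the reflection of $M_{i-1}$ across $\{z=id\}$. Given $j\in\mathbb N$ and $r>0$, let $K$ be the union of the images of $M_0,\dots,M_{2j}$, let $\Omega$ be as in Lemma \ref{Lobstacle}, and define $E=\Omega^{mc}$.
\end{definition}

The boundary curves of the $M_i$ lie in the planes $\{z=id\}$, $0\leq i\leq2j+1$. We call the planes with $1\leq i\leq2j$ \emph{inner}. Together the inner planes contain $j$ copies of $\partial M$, and the two remaining planes together contain one copy.

\begin{lemma}
\label{Llower}
$\displaystyle\int_{\partial\Omega}\omega(\nu_3)H\geq2\pi(2j+1)d$.
\end{lemma}
\begin{proof}
By Theorem \ref{TSpadaro}, $H=0$ on $\partial E\setminus\Omega$. Since $\Omega\subset E$, the rest of $\partial E$ lies in $\partial\Omega$, and there the two outward normals agree. The second derivatives of two $C^{1,1}$ functions agree almost everywhere on the set where the functions agree. Hence the two mean curvatures agree almost everywhere on $\partial E\cap\partial\Omega$. It follows that $H\geq0$ almost everywhere on $\partial E$ and that
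\[
\int_{\partial\Omega}\omega(\nu_3)H\geq\int_{\partial E}\omega(\nu_3)H.
\]
Since $E$ is a global barrier, Lemma \ref{Lsections} applies. Finally, $z(E)\supset z(K)=[0,(2j+1)d]$.
\end{proof}

\subsection*{The boundary term}
We now show that the mean curvature of $\partial\Omega$ is carried by thin tubes about the boundary curves.

\begin{lemma}
\label{Lupper}
There are $r_0>0$ and $C>0$, depending only on $M$, such that for $r<r_0$
\[
\int_{\partial\Omega}\omega(\nu_3)H\leq(1+Cr)\Big(2j\int_{\partial M}\psi(\alpha)+4\psi(T)\,|\partial M|\Big).
\]
\end{lemma}
\begin{proof}
Let $P$ be the set of points at which $\partial\Omega$ is twice differentiable and $\omega(\nu_3)H>0$. It suffices to integrate over $P$. Fix $q\in P$. By Lemma \ref{Lobstacle}, $\dist(q,K)=r$. Let $p\in K$ be a nearest point. The ball of radius $r$ about $p$ lies in $\Omega$, so $q=p+r\nu(q)$.

We use the usual comparison: if a smooth piece of surface $Y\subset\Omega$ has $q$ in its interior, then $Y$ is tangent to $\partial\Omega$ at $q$ and $H(q)\leq H_Y(q)$, both computed with respect to $\nu(q)$.

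Suppose $p$ is the image of an interior point of some $M_i$, with principal curvatures $\pm\mu$ there. Then $\nu(q)$ is normal to $M_i$ at that point. For small $r$, the local parallel surface at distance $r$ is smooth, lies in $\overline{K_r}\subset\Omega$, and passes through $q$. Hence
\[
H(q)\leq\frac{\mu}{1+r\mu}-\frac{\mu}{1-r\mu}\leq0,
\]
contrary to $q\in P$.

Thus $p=\gamma(\sigma)$ for a boundary curve $\gamma$, which we parametrize by arc length. Let $N$ be a horizontal unit normal field along $\gamma$, with $N'=k\gamma'$. Since $\omega(\pm1)=0$, $\nu(q)$ is not vertical, and so for some $t\in\R$ and $\epsilon\in\{\pm1\}$
\[
\nu(q)=\epsilon\sech t\,N(\sigma)+\tanh t\,e,\qquad
q=Y_\epsilon(\sigma,t):=\gamma(\sigma)+r\big(\epsilon\sech t\,N(\sigma)+\tanh t\,e\big).
\]
For small $r$ the tube $Y_\epsilon$ is an immersed surface contained in $\Omega$, with mean curvature and area element
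\[
H_Y=\frac1r+\frac{\epsilon k\sech t}{1+\epsilon rk\sech t}>0,\qquad
dA_Y=r\sech t\,(1+\epsilon rk\sech t)\,d\sigma\,dt.
\]
Therefore $H(q)\leq H_Y(\sigma,t)$, and with $C=2\max|k|$,
\begin{equation}
\label{Etube}
\omega(\nu_3)H_Y\,dA_Y\leq(1+Cr)\,\omega(\tanh t)\sech t\,d\sigma\,dt.
\end{equation}

It remains to determine which $(\epsilon,t)$ can occur for a given $\sigma$. If $\gamma$ lies in an inner plane, two mirror-image copies of $M$ leave $\gamma(\sigma)$. Their inward conormals are
\[
\xi_\pm=\delta\tanh\alpha\,N\pm\sech\alpha\,e,
\]
where $\alpha=\alpha(\sigma)$ and $\delta=\delta(\sigma)\in\{\pm1\}$. As $p$ is a nearest point, $\langle\nu(q),\xi_\pm\rangle\leq0$ for both signs. After multiplying by $\cosh t\cosh\alpha$, this reads
\[
|\sinh t|\leq-\epsilon\delta\sinh\alpha.
\]
So either $t=0$, or else $\epsilon=-\delta$ and $|t|\leq\alpha$. The integral of $\omega(\tanh t)\sech t$ over these parameters is $2\psi(\alpha)$. If $\gamma$ lies in one of the two remaining planes, we allow all $(\epsilon,t)$, and the integral is $4\psi(T)$.

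The images of these sets of parameters cover $P$. The lemma follows from \eqref{Etube} and the area formula, upon summing over the boundary curves.
\end{proof}

\begin{prop}
\label{Pslab}
If a minimal surface $M$ spans a horizontal slab of height $d$, then
$\displaystyle\int_{\partial M}\psi(\alpha)\geq2\pi d$.
\end{prop}
\begin{proof}
Combining Lemmas \ref{Llower} and \ref{Lupper} and letting $r\searrow0$,
\[
2\pi(2j+1)d\leq2j\int_{\partial M}\psi(\alpha)+4\psi(T)\,|\partial M|.
\]
Divide by $2j$ and let $j\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Tlength}]
After a rotation the slab is horizontal, and the bound follows from Proposition \ref{Pslab} because $\psi\leq1/\sinh T$. The closure of $\Cat$ has $d=2T$ and boundary length $4\pi\cosh T=4\pi T\sinh T$.
\end{proof}

\section{Proof of Theorem \ref{Tmain}}
\label{S:proof}

We may assume $|\Sigma|<\infty$. By Lemma \ref{Lproper}, for almost every $s$ some component of $\Sigma_s$ spans a slab of height $2s$. Since $\psi\geq0$, Proposition \ref{Pslab} gives \eqref{Eslab}. By Proposition \ref{Preduce}, it remains to find $h$ and $m$.

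Condition \ref{Preduce}.(iii) leaves no choice. For $0<s<T$ its two sides must agree to first order at $\alpha=s$, which by Remark \ref{Rpsi} means
\begin{equation}
\label{Eode}
h(s)=\sinh2s,\qquad m'(s)+s\,h(s)=\cosh^2s.
\end{equation}

\begin{definition}
\label{Dweights}
Let $h$ and $m$ be the solution of \eqref{Eode} with $m(0)=0$, namely
\[
h(s)=\sinh2s,\qquad m(s)=\sinh s\,(\cosh s-s\sinh s).
\]
\end{definition}

\begin{lemma}
\label{Lweights}
The functions $h$ and $m$ satisfy \ref{Preduce}.(i)-(iii).
\end{lemma}
\begin{proof}
Item (i) is clear, and (ii) holds because $T\sinh T=\cosh T$. For (iii), fix $s\in[0,T]$ and let
\[
G(\alpha)=\cosh^2\alpha-m'(s)-h(s)\psi(\alpha)\cosh\alpha.
\]
For $\alpha\leq T$, Remark \ref{Rpsi} and \eqref{Eode} give
\[
G(\alpha)=\cosh^2\alpha-\cosh^2s-(\alpha-s)\sinh2s.
\]
Since $\cosh^2$ is strictly convex, this is nonnegative and vanishes only at $\alpha=s$. For $\alpha>T$,
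\[
G'(\alpha)=\sinh\alpha\,\Big(2\cosh\alpha-\frac{\sinh2s}{\sinh T}\Big)\geq2\sinh\alpha\,(\cosh\alpha-\cosh T)>0,
\]
so $G(\alpha)>G(T)\geq0$.
\end{proof}

This completes the proof of Theorem \ref{Tmain}.

\begin{remark}
\label{Rflux}
The result of \cite{CD} compares $\Sigma$ with a catenoid having the same vertical flux. Let $\Sigma$ be a nonempty minimal surface of finite area, properly immersed in $\{|z|<a\}$ with $a\leq T$. Lemma \ref{Lproper} holds in any slab, and integrating over $(0,a)$ in \eqref{Echain} gives
\[
|\Sigma|\geq|\Cat\cap\{|z|<a\}|+2m(a)(F-2\pi).
\]
Taking $F=2\pi$ and rescaling, we obtain the comparison at equal flux without any orientation hypothesis, provided $F\geq\pi d/T$, where $d$ is the height of the slab. Our argument does not give that comparison for smaller flux. It is also restricted to surfaces in $\R^3$, since Lemma \ref{Lsections} relies on the sections being planar domains.
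\end{remark}

\appendix
\section{}

\begin{proof}[Proof of Lemma \ref{Lobstacle}]
Write $\operatorname{Per}$ for perimeter and $|\cdot|$ for volume. Intersecting a set with a ball does not increase its perimeter. By compactness there is therefore a set $\Omega$ of least perimeter among bounded sets containing $K_r$.

Let $V$ be a bounded set of finite perimeter and $B$ a ball of radius $r$. The divergence theorem, applied to the radial field of $B$, gives $\operatorname{Per}(V\cap B)\geq\frac3r|V\cap B|$, while $\operatorname{Per}(B)=\frac3r|B|$. Hence
\[
\operatorname{Per}(V\cup B)\leq\operatorname{Per}(V)+\operatorname{Per}(B)-\operatorname{Per}(V\cap B)
\leq\operatorname{Per}(V)+\tfrac3r|B\setminus V|.
\]
The set $K_r$ is a countable union of such balls. Adding them one at a time and using lower semicontinuity,
\[
\operatorname{Per}(\Omega)\leq\operatorname{Per}(V\cup K_r)
\leq\operatorname{Per}(V)+\tfrac3r|K_r\setminus V|
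\leq\operatorname{Per}(V)+\tfrac3r|\Omega\setminus V|.
\]
Thus $\Omega$ is an almost minimizer of perimeter in $\R^3$. By \cite[Theorems 21.8 and 28.1]{Maggi}, it agrees up to a null set with a compact domain with $C^{1,\beta}$ boundary, for some $\beta>0$. We take this domain as $\Omega$, and it contains the open set $K_r$. Outward and inward variations in the last inequality show that the distributional mean curvature satisfies $0\leq H\leq3/r$. Away from $\overline{K_r}$ the constraint is inactive, so there $\partial\Omega$ is a smooth minimal surface.

It remains to bound second derivatives. Locally $\Omega$ is the region below the graph of a $C^{1,\beta}$ function $u$. Since $H$ is bounded, difference quotients and the Calder\'on-Zygmund estimates give $u\in W^{2,p}_{\mathrm{loc}}$ for all $p<\infty$. Moreover $Lu:=a^{ij}\partial_{ij}u=-H$ almost everywhere, where the coefficients $a^{ij}=a^{ij}(Du)$ are H\"older continuous and uniformly elliptic. Below, constants are uniform on compact subsets of the chart.

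Let $\Lambda$ be the closed set over which the graph touches $\overline{K_r}$. Fix $w_0\in\Lambda$, and let $\ell$ be the affine function tangent to $u$ at $w_0$. A ball of radius $r$ touches the graph from below there, so $u-\ell\geq-C|w-w_0|^2$ near $w_0$. For small $\rho$, the function $v=u-\ell+C\rho^2$ is therefore nonnegative on $B_\rho(w_0)$, with $v(w_0)=C\rho^2$ and $|Lv|\leq3/r$. The Harnack inequality \cite[Theorems 9.20 and 9.22]{GT} gives $v\leq C'\rho^2$ on $B_{\rho/4}(w_0)$. Consequently
\begin{equation}
\label{Equad}
|u(w)-\ell(w)|\leq C''|w-w_0|^2\qquad\text{near }w_0.
\end{equation}

As $u$ is twice differentiable almost everywhere, \eqref{Equad} bounds $D^2u$ almost everywhere on $\Lambda$. Now let $w$ lie at a small distance $\rho>0$ from $\Lambda$, and let $w_0\in\Lambda$ be a nearest point. On $B_\rho(w)$ we have $L(u-\ell)=0$ and $|u-\ell|\leq4C''\rho^2$, so the interior Schauder estimate bounds $D^2u(w)$ independently of $\rho$. Hence $u\in W^{2,\infty}_{\mathrm{loc}}$, and $\partial\Omega$ is $C^{1,1}$.
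\end{proof}

\end{document}
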